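# Superrigidity of discrete series and rank rigidity for von Neumann algebras of lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** As an approach to the Ramanujan–Petersson conjecture, Rădulescu proposed to classify the unitary representations of an $S$-arithmetic group that have finite von Neumann dimension over its arithmetic subgroup. We solve this problem for the rational points of every simply connected simple group not of type $A_1$ whose archimedean group is noncompact, and for groups such as $\mathrm{SL}_n(\mathbb Z[1/6])$, $n\ge3$. The irreducible representations in question are the discrete series of the real group, up to finite-dimensional twists. For $\mathrm{PGL}_2(\mathbb Z[1/p])$ we show that every Ramanujan exponent occurs, which disproves Rădulescu's conjecture.

The main tool is a rank inequality for commuting actions on semifinite von Neumann algebras. It also shows that $\mathcal L(\mathrm{SL}_m(\mathbb Z))$ embeds in $\mathcal L(\mathrm{SL}_n(\mathbb Z))$ only if $m\le n$, and that the factor of any lattice in a centre-free noncompact simple Lie group is prime.

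## 1. Introduction

### 1.1. A converse to the Atiyah–Schmid theorem

A *projective representation* of a group $\Lambda$ is a homomorphism $\pi:\Lambda\to PU(H)$. It has *finite dimension over* a subgroup $\Gamma$ if there is a positive trace-class operator $T$ with

$$\sum_{\gamma\in\Gamma}\pi(\gamma)T\pi(\gamma)^*=1 .$$

Equivalently, $H$ is a module of finite Murray–von Neumann dimension $\dim_\Gamma\pi=\operatorname{Tr}T$ over a twisted group von Neumann algebra of $\Gamma$.

Let $\Gamma$ be a lattice in a semisimple Lie group $G$, and let $\sigma$ be a discrete series representation of formal degree $d_\sigma$. Then $\dim_\Gamma\sigma=d_\sigma\operatorname{vol}(G/\Gamma)$ [AS, GHJ]; see [Y] for extensions. Restriction therefore gives representations of finite $\Gamma$-dimension of any group $\Lambda$ between $\Gamma$ and its commensurator.

Rădulescu [R] asked for the classification of all such representations of $\Lambda$. He parametrized the extensions of the regular representation by a nonabelian cohomology set $H^1(\Lambda,\mathcal U(\mathcal P))$, where $\mathcal P$ is a II$_1$ factor, but did not compute this set. Operator-algebraic superrigidity [Be, CP] does not apply: it requires $\pi(\Lambda)''$ to be finite, whereas here $\pi(\Lambda)''$ may be $B(H)$.

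Let $\mathbf G\subset \mathrm{GL}_N$ be a simply connected, absolutely almost simple group over a number field $k$. Let $S$ be any set of finite places, and put

$$G=\prod_{v\mid\infty}\mathbf G(k_v),\qquad \Gamma=\mathbf G(\mathcal O_k),\qquad \Lambda=\mathbf G(\mathcal O_{k,S}),\qquad r_v=\operatorname{rank}_{k_v}\mathbf G .$$

Assume that $G$ is noncompact.

**Theorem A.** *Suppose that*

$$\sum_{v\in S,\ r_v\ge2} r_v>\operatorname{rank}_{\mathbb R}G. \tag{1}$$

*Then every projective representation $\pi$ of $\Lambda$ of finite $\Gamma$-dimension is a direct sum of representations $\sigma|_\Lambda\otimes\rho$. Here $\rho$ is finite-dimensional, and $\sigma$ is a continuous projective representation of $G$ contained in a multiple of a twisted regular representation.*

*If $\pi$ is irreducible, then $\sigma$ belongs to the projective discrete series of $G$, and*

$$\dim_\Gamma\pi=d_\sigma\operatorname{vol}(G/\Gamma)\dim\rho .$$

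Condition (1) holds for $\Lambda=\mathbf G(k)$ whenever $\mathbf G$ is not of type $A_1$, because $\mathbf G$ splits at infinitely many places. For split groups of rank at least two over $\mathbb Q$, any two primes suffice.

**Corollary.** *For $n\ge2$, the irreducible projective representations of $\mathrm{Sp}_{2n}(\mathbb Q)$ of finite dimension over $\mathrm{Sp}_{2n}(\mathbb Z)$ are exactly the restrictions of the projective discrete series of $\mathrm{Sp}_{2n}(\mathbb R)$. For $n\geq3$, neither $\mathrm{SL}_n(\mathbb Q)$ nor $\mathrm{SL}_n(\mathbb Z[1/6])$ has an irreducible projective representation of finite dimension over $\mathrm{SL}_n(\mathbb Z)$.*

### 1.2. Group von Neumann algebras

In this paper a *simple group* is either

- a noncompact connected simple Lie group with finite centre, or
- the group of points of a simply connected, almost simple, isotropic algebraic group over a $p$-adic field.

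The *rank* of a finite product of simple groups is the sum of their split ranks.

**Theorem B.** *Let $\Gamma$ be a discrete subgroup of a connected semisimple Lie group $G$ with finite centre and real rank $r\ge 1$. Let $N$ be a nonzero corner of a matrix algebra over $\mathcal L(\Gamma)$.*

1. *Let $\Gamma'$ be a lattice in a product $D$ of simple groups. If $\mathcal L(\Gamma')$ embeds normally in $N$, or if $\Gamma'$ is von Neumann equivalent to $\Gamma$ in the sense of [IPR], then $\operatorname{rank}D\le r$.*
2. *Let $Q_0,\dots,Q_r\subset N$ be commuting unital von Neumann subalgebras, with $Q_0$ diffuse and $Q_1,\dots,Q_r$ factors. Then one of $Q_1,\dots,Q_r$ is amenable.*
3. *If $G$ is simple with trivial centre and $\Gamma$ is a lattice, then $\mathcal L(\Gamma)$ is prime: it is not a tensor product of two II$_1$ factors.*

In particular, $\mathcal L(\mathrm{SL}_m(\mathbb Z))$ embeds in $\mathcal L(\mathrm{SL}_n(\mathbb Z))$ if and only if $m\le n$, and $\mathcal L(\mathrm{PSL}_n(\mathbb Z))$ is prime for all $n\ge2$.

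The earlier results of this kind known to us concern rank-one groups and their products. Cowling and Haagerup [CH] proved non-embedding theorems for lattices in $\mathrm{Sp}(n,1)$. Part 2 for $r=1$ is Ozawa's solidity theorem [Oz], and products of rank-one groups are treated in [OP]. Primeness is due to Ge [Ge] for free groups, to Ozawa in rank one, and to Drimbe, Hoff and Ioana [DHI] for irreducible lattices in products of rank-one groups. Higher-rank lattices are known to be properly proximal [BIP]. The measure-theoretic antecedents are due to Zimmer [Z].

In October 2026 OpenAI announced a solution of Connes's isomorphism problem for higher-rank arithmetic lattices. We know that work only through the account in [SF], and we do not use it. We claim no priority for consequences about isomorphisms, and a version of that result for products could also yield cases of part 3. Parts 1 and 2 concern subalgebras of arbitrary index and need no property (T).

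### 1.3. The Ramanujan–Petersson problem

Let $\Gamma=\mathrm{PSL}_2(\mathbb Z)$, and let $\Lambda_p\subset\mathrm{PSL}_2(\mathbb R)$ be the positive-determinant part of $\mathrm{PGL}_2(\mathbb Z[1/p])$. Let $w$ be the class of $\left(\begin{smallmatrix}0&-1\\p&0\end{smallmatrix}\right)$. Suppose that a projective representation $\pi$ of $\Lambda_p$ extends the twisted regular representation of $\Gamma$. Rădulescu's Hecke operator on $M=\pi(\Gamma)'$ is

$$\Psi_\pi(x)=\sum_{g\in\Gamma w\Gamma/\Gamma}\pi(g)x\pi(g)^* .$$

Let $\nu(\pi)$ be its norm on $L^2(M)\ominus\mathbb C1$. For the discrete series of weight $13$, the inequality $\nu(\pi)\le2\sqrt p$ is the Ramanujan–Petersson conjecture at $p$ for Maass forms of level one. The paper [R] ends by conjecturing that this property is invariant under cocycle perturbation, that is, independent of $\pi$ for a given multiplier.

For several primes we use a different Hecke module. Let $\pi$ be a projective representation of $\Lambda=\mathrm{SL}_2(\mathbb Z[1/S])$. Let $\mathcal K_\pi$ be the representation of $\mathrm{SL}_2(\mathbb R)\times\prod'_{p\in S}\mathrm{SL}_2(\mathbb Q_p)$ induced from $\pi\otimes\bar\pi$. Consider the action of $\mathrm{SL}_2(\mathbb Q_p)$ on the orthogonal complement of its invariant vectors in $\mathcal K_\pi$. We say that $\pi$ *has a gap at $p$* if this action has no almost invariant vectors, and *is Ramanujan at $p$* if it is tempered.

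**Theorem C.**

1. *Let $p$ be odd, and fix either the trivial multiplier or that of weight $13$. For every $t\in[2\sqrt p,p+1)$, the corresponding regular representation of $\Gamma$ has an irreducible extension $\pi$ to $\Lambda_p$ with this multiplier and with $\nu(\pi)=t$. Hence Rădulescu's conjecture is false.*
2. *Let $\pi$ be an irreducible projective representation of $\mathrm{SL}_2(\mathbb Z[1/S])$ of finite dimension over $\mathrm{SL}_2(\mathbb Z)$. If $\pi$ has a gap at two primes, then it satisfies the conclusion of Theorem A.*
3. *The Ramanujan–Petersson conjecture for $\mathrm{SL}_2/\mathbb Q$ holds at all finite places if and only if some irreducible projective representation of $\mathrm{SL}_2(\mathbb Q)$ of finite dimension over $\mathrm{SL}_2(\mathbb Z)$ is Ramanujan at every prime.*

We do not improve the known bounds towards the Ramanujan–Petersson conjecture. We also leave open whether the gap hypothesis in part 2 can be removed, and whether one prime suffices in Theorem A for $\mathrm{SL}_n$, $n\geq3$.

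### 1.4. The rank theorem

Let a unimodular group $G$ act on a semifinite von Neumann algebra $(\mathcal M,\operatorname{Tr})$, preserving the trace. A *cutoff* is an element $T\in\mathcal M_+$ with $\operatorname{Tr}T<\infty$ and $\int_G g(T)\,dg=1$.

**Theorem D.** *Let $G$ be a connected semisimple Lie group with finite centre, and let $D$ be a product of simple groups with $\operatorname{rank}D>\operatorname{rank}_{\mathbb R}G$. Suppose that $G\times D$ acts continuously on $(\mathcal M,\operatorname{Tr})$, preserving the trace, and that $G$ has a cutoff. Then some simple factor of $D$ has almost invariant vectors in $L^2(\mathcal M)$.*

The proof pushes an $\mathcal M$-valued measure down the strata of the maximal Satake compactification, one stratum for each unit of rank of $D$. Lemma 3.1 is a form of Ozawa's argument at infinity, as developed in [BIP, DKP, IPR]. Lemma 3.2 uses the stabilization idea of [MP]. The main new step is Lemma 3.3, which bounds the mass of a compact part of a boundary stratum by a unitary matrix coefficient. We also borrow the partial flip from [IM] and the use of continuous elements from [CP].

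## 2. Preliminaries

In Sections 2–4, $G$ is a connected semisimple Lie group with finite centre and real rank $r$. Von Neumann algebras are nonzero and have separable predual. The trace $\operatorname{Tr}$ is normal, faithful and semifinite. Actions are continuous and trace preserving.

### 2.1. Cutoffs

If $T,T'$ are cutoffs and $x\in\mathcal M^G$, then

$$\operatorname{Tr}(Tx^*x)=\int_G\|g(T')^{1/2}xT^{1/2}\|_2^2\,dg=\int_G\|T'^{1/2}x\,g^{-1}(T)^{1/2}\|_2^2\,dg=\operatorname{Tr}(T'xx^*).$$

Thus $\tau(x)=\operatorname{Tr}(Tx)$ is a finite normal trace on $\mathcal M^G$ that does not depend on $T$. In particular, $\tau$ is invariant under every trace-preserving automorphism commuting with $G$. It is faithful: if $x\ge0$ and $\tau(x)=0$, then $\operatorname{Tr}x=\int\operatorname{Tr}(g(T)x)\,dg=0$.

### 2.2. Induction

Let $\Delta$ be a discrete subgroup of a second countable unimodular group $J$, and let $\Delta$ act on $(\mathcal M_0,\operatorname{Tr})$. The algebra $\operatorname{Ind}_\Delta^J\mathcal M_0$ consists of the bounded measurable maps $a:J\to\mathcal M_0$ with $a(\delta x)=\delta(a(x))$. It carries the trace $\int_{\Delta\backslash J}\operatorname{Tr}a$ and the right translation action of $J$. Its $L^2$-space is the unitary representation induced from $L^2(\mathcal M_0)$.

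Suppose that $J=G\times D$. Let $B\subset D$ have finite measure, and let $T_0\ge0$ have finite trace, with

$$\sum_{\delta\in\Delta}1_B(\delta_D^{-1}d)\,\delta(T_0)=1\qquad(d\in D). \tag{2}$$

Choose $\chi\in C_c(G)_+$ of integral one. Then

$$T(g,d)=\sum_\delta\chi(\delta_G^{-1}g)\,1_B(\delta_D^{-1}d)\,\delta(T_0)$$

is a cutoff for $G$. Indeed, it is bounded by $\|\chi\|_\infty$, its $G$-translates integrate to $1$, and its trace is $\operatorname{vol}(B)\operatorname{Tr}T_0$.

### 2.3. Simple groups

Let $V$ be a unitary representation of a simple group without nonzero invariant vectors. We use two theorems.

- **Howe–Moore** [HM]. The matrix coefficients of $V$ vanish at infinity.
- **Cowling, Oh** [Cow, Oh]. If the rank is at least two, some tensor power of $V$ is contained in a multiple of the regular representation. Consequently no closed nonamenable subgroup has almost invariant vectors in $V$.

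**Lemma 2.1.** *Let $D$ be a product of simple groups, of rank $m$. There are closed simple subgroups $D_1,\dots,D_m$, each contained in a factor of $D$, and elements $a_j\in D_j$, such that $a_j^n\to\infty$ and $D_j$ commutes with $a_1,\dots,a_{j-1}$. We may take $D_1$ to be any given factor. A factor of rank one contributes only itself.*

*Proof.* Take a simple factor $D_1$ and a maximal split torus in it. Choose $a_1$ with $a_1^n\to\infty$ in the one-dimensional subtorus killed by all but one of the simple roots. The derived group of the corresponding Levi subgroup commutes with $a_1$ and has rank one less than $D_1$. In the $p$-adic case it is again simply connected. In the real case its identity component has finite centre. Continue with its noncompact simple factors and the remaining factors of $D$. ∎

### 2.4. The maximal Satake compactification

Let $X=G/K_\infty$ be the symmetric space, with base point $o$. Let $G=K_\infty\overline{A^+}K_\infty$ be a Cartan decomposition, and let $\Pi$ be the set of simple roots, so that $|\Pi|=r$. Let $P_I$, $I\subset\Pi$, be the standard parabolic subgroups, with $P_\Pi=G$ and $P_\emptyset=P$ minimal.

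The maximal Satake compactification $\overline X$ has the following standard properties [BJ, Part I].

- It is a compact metrizable $G$-space with orbits $X_I$, $I\subset\Pi$. The orbit $X_\Pi=X$ is open, and $\overline{X_I}=\bigcup_{I'\subset I}X_{I'}$.
- $X_I=G\times_{P_I}Y_I$, where $Y_I$ is the symmetric space of the semisimple part of $P_I$. Thus there is an equivariant fibration $p_I:X_I\to G/P_I$ with a $G$-invariant Riemannian metric along the fibres.
- Point stabilizers are compact extensions of solvable groups, and hence amenable.
- Let $a_n\in A$. If $\alpha(\log a_n)$ converges for $\alpha\in I$ and tends to $+\infty$ for $\alpha\in\Pi\setminus I$, then $a_no$ converges to a point of $Y_I$.

**Lemma 2.2.** *Let $g_n,s\in G$. If $g_no\to x\in X_I$ and $g_nso\to y$, then $y\in X_I$ and $p_I(y)=p_I(x)$.*

*Proof.* Write $g_n=k_na_nk_n'$ in the Cartan decomposition. Write $k_n'so=u_nb_no$, with $b_n\in A$ and $u_n$ in the unipotent group of the negative roots. Pass to a subsequence along which $k_n\to k$, both $u_n$ and $b_n$ converge, and each $\alpha(\log a_n)$ converges in $[0,\infty]$. The simple roots with finite limit are those in $I$, and $x\in kY_I$. Now

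$$g_nso=k_n(a_nu_na_n^{-1})\,a_nb_no .$$

Conjugation by $a_n$ contracts to zero every negative root space outside the span of $I$. So $a_nu_na_n^{-1}$ converges to an element of $P_I$. Also $a_nb_no$ converges to a point of $Y_I$. Hence $y\in kY_I$. ∎

## 3. Proof of the rank theorem

Let $D$ be any locally compact group, possibly discrete. Fix an action of $G\times D$ on $\mathcal M$ and a cutoff $T$ for $G$.

A *covariant measure* is a unital positive $G$-equivariant map $\Phi:C(\overline X)\to\mathcal M$. It extends canonically to a completely positive equivariant map on bounded Borel functions, and we write $\Phi(C)=\Phi(1_C)$. The covariant measures form a compact space for pointwise weak* convergence. The group $D$ acts on this space by the homeomorphisms $h\Phi=h\circ\Phi$. The basic example is

$$F(f)=\int_G f(go)\,g(T)\,dg .$$

Put $\mu_\Phi=\operatorname{Tr}(T\Phi(\cdot))$. This is a measure on $\overline X$ of mass $\operatorname{Tr}T$. Since $\Phi(X_I)\in\mathcal M^G$ and $\tau$ is $D$-invariant,

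$$\mu_{h\Phi}(X_I)=\mu_\Phi(X_I)\qquad(h\in D). \tag{3}$$

For $\varphi\in C(G/P_I)$, let $\tilde\varphi$ equal $\varphi\circ p_I$ on $X_I$ and $0$ elsewhere. The *marginal* $\Phi_I:C(G/P_I)\to\mathcal M$ is defined by $\Phi_I(\varphi)=\Phi(\tilde\varphi)$.

**Lemma 3.1.** *Let $\Phi$ be the limit of a net $d_nF$ with $d_n\in D$. If $h\in D$ commutes with every $d_n$, then $h\circ\Phi_I=\Phi_I$ for all $I$.*

*Proof.* Fix $R\in \mathcal M_+$ of finite trace such that $\int_Gg(R)\,dg\le c1$ for some $c<\infty$. For $b\in L^1(\mathcal M)$, define a complex measure on $G$ by

$$m_n(b)=\operatorname{Tr}\big(R\cdot gd_n(b)\big)\,dg .$$

If $b\ge0$, this measure is positive and has mass at most $c\operatorname{Tr}b$. So the linear maps $m_n$ are uniformly bounded.

Regard $m_n(b)$ as a Radon measure on the Stone–Čech compactification $\beta G$. After passing to a subnet, $m_n(b)$ has a weak* limit $m(b)$ for every $b$. Right translations of $G$ extend to homeomorphisms of $\beta G$. For $s\in G$, the measure $m(s(b))$ is the image of $m(b)$ under right translation by $s^{-1}$, because the same holds for each $m_n$.

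Let $j:\beta G\to\overline X$ extend $g\mapsto go$. By Lemma 2.2, the bounded Borel function $\tilde\varphi\circ j$ is invariant under right translations. Therefore $b\mapsto\int\tilde\varphi\circ j\;dm(b)$ is a bounded $G$-invariant functional on $L^1(\mathcal M)$. It has the form $b\mapsto\operatorname{Tr}(yb)$ with $y\in\mathcal M^G$. Both $T$ and $h(T)$ are cutoffs, so by §2.1 it takes the same value at $T$ and at $h(T)$.

By construction, $j_*m(T)=\operatorname{Tr}(R\,\Phi(\cdot))$. Since $h$ commutes with the $d_n$, also $j_*m(h(T))=\operatorname{Tr}(R\,h\Phi(\cdot))$. We obtain

$$\operatorname{Tr}\big(R\,\Phi(\tilde\varphi)\big)=\operatorname{Tr}\big(R\,h\Phi(\tilde\varphi)\big).$$

It remains to see that the admissible elements $R$ separate the points of $\mathcal M$. They include $T_C^{1/2}aT_C^{1/2}$, where $a\in\mathcal M_+$, $C\subset G$ is compact, and $T_C=\int_Cg(T)\,dg$. These suffice, because $T_C\uparrow1$. ∎

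**Lemma 3.2.** *Suppose that there is a nonzero positive $G$-equivariant map $E:C(G/P)\to\mathcal M^D$. Then $D$ has almost invariant vectors in $L^2(\mathcal M)$.*

*Proof.* Normalize so that $\|E\|=1$. The Hilbert $\mathcal M^D$-module $C(G/P)\otimes_E\mathcal M^D$ is countably generated. By Kasparov's stabilization theorem (see [MP]), it embeds in $\ell^2(\mathcal M^D)$. So there is a linear map $V$ from $C(G/P)$ to columns with entries in $\mathcal M^D$ such that

$$V(f)^*V(f')=E(\bar ff').$$

For $\xi\in C_c(G\times G/P)$ and $s\in G$, put $(s\xi)(g,z)=\xi(s^{-1}g,s^{-1}z)$. Define

$$a_\xi(g)=g\Big(V\big(z\mapsto\xi(g,gz)\big)\Big),\qquad \Theta_\xi(x)=\int_Ga_\xi(g)^*\,g(x)\,a_\xi(g)\,dg ,$$

where $g(x)$ acts on a column entry by entry. The map $\Theta_\xi:\mathcal M\to\mathcal M$ is normal, completely positive and $D$-equivariant. Equivariance of $E$ and a change of variable give

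$$a_\xi(g)^*a_\xi(g)=E\big(|\xi(g,\cdot)|^2\big),\qquad s\circ\Theta_\xi=\Theta_{s\xi}. \tag{4}$$

Since $P$ is amenable, the action of $G$ on $G/P$ is topologically amenable [AD]. Thus there are $\xi_n\in C_c(G\times G/P)$ with $\int|\xi_n(g,z)|^2dg=1$ for all $z$, and

$$\varepsilon_n(s)^2:=\sup_z\int_G|(s\xi_n-\xi_n)(g,z)|^2\,dg\longrightarrow0\qquad(s\in G).$$

Put $\Theta_n=\Theta_{\xi_n}$. By (4) and the Cauchy–Schwarz inequality,

$$\Theta_n(1)=E(1),\qquad \|s\circ\Theta_n-\Theta_n\|\le2\varepsilon_n(s).$$

The preadjoints $\Theta_{n*}$ are therefore contractions of $L^1(\mathcal M)$ that tend pointwise to zero on the closed span of the elements $s(b)-b$. This closed span is the preannihilator of $\mathcal M^G$. By §2.1, it contains $h(T)-T$ for every $h\in D$.

Set $b_n=\Theta_{n*}(T)\ge0$. Then $\operatorname{Tr}b_n=\tau(E(1))>0$ does not depend on $n$, and

$$\|h(b_n)-b_n\|_1=\|\Theta_{n*}(h(T)-T)\|_1\longrightarrow0 .$$

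The convergence is uniform for $h$ in compact sets, since $h\mapsto h(T)$ is continuous in $L^1$. By the Powers–Størmer inequality, the vectors $b_n^{1/2}$ are almost invariant. ∎

**Lemma 3.3.** *Suppose that $D$ has no almost invariant vectors in $L^2(\mathcal M)$. Let $\Phi$ be a covariant measure whose marginal $\Phi_I$ is $D$-invariant, and let $C\subset X_I$ be compact. Then*

$$\inf_{h\in D}\mu_{h\Phi}(C)=0 .$$

*If $D$ is simple, then $\mu_{h\Phi}(C)\to0$ as $h\to\infty$.*

*Proof.* **Step 1: a unitary representation of $D$.** For $f,f'\in C_c(X_I)$, let $(f|f')\in C(G/P_I)$ be the integral of $f\bar f'$ along the fibres of $p_I$. A fibre that is a point has volume one. Put $\mathcal H=L^2(\mathcal M)$. Let $\widetilde{\mathcal H}$ be the separated completion of $C_c(X_I)\odot\mathcal H$ for the form

$$\langle f\otimes\eta,f'\otimes\eta'\rangle=\big\langle\Phi_I((f|f'))\,\eta,\eta'\big\rangle .$$

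It carries four actions:

- $G$ acts diagonally.
- $D$ acts on the second leg. This action is unitary because $\Phi_I$ is $D$-invariant.
- $\mathcal M$ acts by right multiplication on the second leg.
- $C_b(X_I)$ acts by multiplication on the first leg. Denote this representation by $\kappa$.

Let $\mathcal X$ be the space of bounded operators $\zeta:\mathcal H\to\widetilde{\mathcal H}$ that intertwine both $G$ and the right action of $\mathcal M$. For $\zeta,\zeta'\in\mathcal X$ we have $\zeta'^*\zeta\in\mathcal M^G$. Let $\mathcal V$ be the completion of $\mathcal X$ for the inner product

$$\langle\zeta,\zeta'\rangle=\tau(\zeta'^*\zeta)=\langle\zeta T^{1/2},\zeta'T^{1/2}\rangle .$$

The group $D$ acts on $\mathcal X$ by $h\cdot\zeta=h\zeta h^{-1}$. Since $\tau$ is $D$-invariant, this defines a continuous unitary representation on $\mathcal V$.

**Step 2: $\mathcal V$ has no nonzero invariant vector.** Otherwise some element of $\mathcal X$ has a nonzero projection onto $\mathcal V^D$. This projection is a limit of convex combinations of its translates. These combinations are bounded in operator norm. A weak operator cluster point lies in $\mathcal X$ and represents the projection. So $\mathcal X$ contains a nonzero $D$-invariant element $\zeta$.

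Then $f\mapsto\zeta^*\kappa(f)\zeta$ is a positive $G$-equivariant map $C_b(X_I)\to\mathcal M^D$ that is nonzero at $1$. The stabilizer of a point $x_0\in X_I$ is amenable, so it fixes a probability measure $\mathsf m$ on $G/P$. The formula

$$\varphi\mapsto\Big(gx_0\mapsto\int\varphi\,d(g\mathsf m)\Big)$$

defines a unital positive equivariant map $C(G/P)\to C_b(X_I)$. By Lemma 3.2, the composite of these two maps contradicts our hypothesis.

**Step 3: the mass of $C$ is bounded by a matrix coefficient.** For $f\in C_c(X_I)$, let $\hat f(x)$ be the integral of $f$ over the unit ball about $x$ in its fibre. The volume $v$ of this ball does not depend on $x$, and

$$|\hat f(x)|^2\le v\,(f|f)(p_I(x)).$$

Applied to linear combinations of $f_1,\dots,f_l$, this is an inequality between matrix-valued functions. The Schwarz inequality for the completely positive map $\Phi$ then gives

$$\Big\|\sum_i\Phi(\hat f_i)\eta_i\Big\|^2\le\sum_{i,j}\big\langle\Phi(\overline{\hat f_j}\hat f_i)\eta_i,\eta_j\big\rangle\le v\,\Big\|\sum_if_i\otimes\eta_i\Big\|^2 .$$

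Here functions on $X_I$ are extended by zero. Hence $\zeta_0^*(f\otimes\eta)=\Phi(\hat f)\eta$ defines an element $\zeta_0\in\mathcal X$.

Choose $f\ge0$ with $\hat f\ge1_C$. Then

$$\mu_{h\Phi}(C)\le\operatorname{Tr}\big(T\,h\Phi(\hat f)\big)=\big\langle(h\cdot\zeta_0)T^{1/2},\,f\otimes T^{1/2}\big\rangle .$$

The functional $\zeta\mapsto\langle\zeta T^{1/2},f\otimes T^{1/2}\rangle$ is bounded on $\mathcal V$. So the right side is a nonnegative matrix coefficient of $\mathcal V$.

By Step 2, the closed convex hull of $D\cdot\zeta_0$ contains $0$, so this coefficient has infimum zero. If $D$ is simple, it vanishes at infinity by Howe–Moore. ∎

**Proposition 3.4.** *Let $D_1,\dots,D_m$ be closed subgroups of $D$, none of which has almost invariant vectors in $L^2(\mathcal M)$. Let $B_0\subset D$, and let $B_j\subset D_j$ for $1\le j\le m$. Assume, for each $j\geq1$, that*

- *$D_j$ commutes with $B_0,\dots,B_{j-1}$;*
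- *either $B_j=D_j$, or $D_j$ is simple and $B_j$ is not relatively compact.*

*Then every $\Phi\in\overline{B_0F}$ satisfies $\mu_\Phi(X_I)=0$ whenever $|I|<m$. In particular $m\le r$.*

*Proof.* Let $1\le j\le m$. Suppose that $\Phi\in\overline{B_{j-1}\cdots B_0F}$ and $\mu_\Phi(X_I)=c>0$.

By Lemma 3.1, the marginal $\Phi_I$ is $D_j$-invariant. By Lemma 3.3, there are $h_n\in B_j$ with $\mu_{h_n\Phi}(C)\to0$ for every compact $C\subset X_I$. By (3), $\mu_{h_n\Phi}(X_I)=c$ for all $n$.

Let $\Phi'\in\overline{B_j\cdots B_0F}$ be a cluster point of $h_n\Phi$, and let $Z$ be the closed set $\overline{X_I}\setminus X_I$. Suppose that $f\in C(\overline X)_+$ equals $1$ near $Z$. Then $f=1$ on $X_I$ outside a compact subset, so $\mu_{\Phi'}(f)\ge c$. It follows that $\mu_{\Phi'}(Z)\ge c$. Thus $\mu_{\Phi'}(X_{I'})>0$ for some $I'\subsetneq I$.

If $\Phi\in\overline{B_0F}$ and $\mu_\Phi(X_I)>0$, this step can be performed $m$ times in succession. Hence $|I|\ge m$. Taking $B_0=\{1\}$ and $I=\Pi$ gives $m\le r$. ∎

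**Proof of Theorem D.** Suppose that no factor of $D$ has almost invariant vectors. By the theorem of Cowling and Oh, none of the subgroups $D_j$ in Lemma 2.1 has them. Proposition 3.4, with $B_j=\{a_j^n:n\ge1\}$, gives $\operatorname{rank}D\le r$. This is a contradiction. ∎

## 4. Proof of Theorem B

Write $N=e(M_n(\mathbb C)\otimes\mathcal L(\Gamma))e$ and $H=e(\mathbb C^n\otimes\ell^2\Gamma)$. The right regular representation of $\Gamma$ commutes with $N$, and it induces an action of $\Gamma$ on $B(H)$ by conjugation. This action has the cutoff $T_0=e(1\otimes e_1)e$, where $e_1$ is the projection onto $\mathbb C\delta_1$.

### Part 1

In both cases there is an action of $\Gamma\times\Gamma'$ on a semifinite algebra $\mathcal M_0$ with two properties: $\Gamma$ has a cutoff, and $L^2(\mathcal M_0)$ is contained in a multiple of the regular representation of $\Gamma'$.

For an embedding, which we may assume unital by shrinking $e$, take $\mathcal M_0=B(H)$. A von Neumann equivalence is by definition an action of $\Gamma\times\Gamma'$ for which each group has a cutoff that is a projection. Such an action has both properties.

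Let $\mathcal M=\operatorname{Ind}_{\Gamma\times\Gamma'}^{G\times D}\mathcal M_0$. Condition (2) holds with $B$ a fundamental domain for $\Gamma'$, so $G$ has a cutoff. As a representation of $D$, the space $L^2(\mathcal M)$ is a multiple of $\operatorname{Ind}_{\Gamma'}^DL^2(\mathcal M_0)$. It is therefore contained in a multiple of $L^2(D)$. So no closed nonamenable subgroup of $D$ has almost invariant vectors, and Theorem D gives $\operatorname{rank}D\le r$. ∎

### Part 2

Let $\mathcal M=\operatorname{Ind}_\Gamma^GB(H)$. The groups $\mathcal U(Q_j)$, with the discrete topology, act on $\mathcal M$ by pointwise conjugation. For each of them, $L^2(\mathcal M)$ is a multiple of the conjugation representation on the Hilbert–Schmidt operators $HS(H)$.

Suppose that $Q_1,\dots,Q_r$ are nonamenable. By Connes's characterization of amenable factors [Con], none of $\mathcal U(Q_1),\dots,\mathcal U(Q_r)$ has almost invariant vectors. Since $Q_0$ is diffuse, $\mathcal U(Q_0)$ has no nonzero invariant vector.

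For compact $C\subset X$ we have $F(C)\in L^2(\mathcal M)$. Thus $\mu_{hF}(C)=\langle hF(C),T\rangle$ is a nonnegative matrix coefficient, and its infimum over $\mathcal U(Q_0)$ is zero. Consequently some $\Phi\in\overline{\mathcal U(Q_0)F}$ satisfies $\mu_\Phi(X)=0$.

Proposition 3.4, with $B_j=\mathcal U(Q_j)$ and $m=r$, shows that $\mu_\Phi$ also vanishes on all other strata. This is impossible, since $\mu_\Phi$ has mass $\operatorname{Tr}T>0$. ∎

### Part 3

Suppose that $M=\mathcal L(\Gamma)=Q_1\bar\otimes Q_2$, with $Q_1,Q_2$ of type II$_1$. Let $\theta$ be the automorphism of $M\bar\otimes M=\mathcal L(\Gamma^2)$ that exchanges the two copies of $Q_2$. Then

$$\theta(M\otimes1)\ \text{ contains both }\ Q_1\otimes1\ \text{ and }\ 1\otimes Q_2 . \tag{5}$$

Apply the construction of part 1 to the embedding $\theta$. It gives an action of $G^2\times D$ on $\mathcal M$, where $D$ is a second copy of $G^2$, and a cutoff $T$ for $G^2$. No closed nonamenable subgroup of $D$ has almost invariant vectors. The Satake compactification for $G^2$ is $\overline X\times\overline X$.

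Choose $D_1,\dots,D_{2r}$ and $a_1,\dots,a_{2r}$ by Lemma 2.1, with $D_1$ the first factor of $D$. We claim that, for every compact $C\subset X$,

$$\mu_{a_1^nF}(C\times\overline X)\to0,\qquad \mu_{a_1^nF}(\overline X\times C)\to0 . \tag{6}$$

Let $\mathcal M_1$ be the fixed algebra of the second factor of $G^2$. It is the algebra induced from $B(\ell^2\Gamma)\bar\otimes M$, from $\Gamma\times\Gamma^2$ to $G\times D$. Its induced trace $\operatorname{Tr}_1$ satisfies

$$\operatorname{Tr}_1\Big(\int_G(1,g)(x)\,dg\Big)=\operatorname{Tr}x\qquad(x\in\mathcal M_+).$$

This follows by unfolding the integral. Indeed, summing a positive operator on $\ell^2\Gamma$ over its conjugates by right translations turns the operator trace into the canonical trace of $M$.

Put $T_1=\int_G(1,g)(T)\,dg$ and $b=\int_{\{g:\,go\in C\}}(g,1)(T_1)\,dg$. For the cutoff of §2.2, both are bounded and have finite $\operatorname{Tr}_1$. For $h\in D$,

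$$\mu_{hF}(C\times\overline X)=\operatorname{Tr}(T\,h(b))=\operatorname{Tr}_1(T_1\,h(b)),$$

which is a matrix coefficient of $L^2(\mathcal M_1)$.

As a representation of $D_1$, this space is a multiple of the one induced from the conjugation action of $\theta(\Gamma\times1)$ on $HS(\ell^2\Gamma)\otimes L^2(M)$. An invariant vector for that action would be central for $\theta(M\otimes1)$. By (5) it would be central for the diffuse algebra $Q_1\otimes1$, and hence zero. So $D_1$ has no invariant vectors, and Howe–Moore gives the first limit in (6). The second follows in the same way, using $1\otimes Q_2$.

Let $\Phi$ be a cluster point of $a_1^nF$. By (6), $\mu_\Phi$ is carried by $(\overline X\setminus X)^2$. The strata in this set have $|I|\le2r-2$.

Apply Proposition 3.4 with $B_0=\{a_1^n:n\ge1\}$, the $2r-1$ groups $D_2,\dots,D_{2r}$, and the powers of $a_2,\dots,a_{2r}$. It shows that all these strata are null. This is a contradiction. ∎

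## 5. Proof of Theorem A

Use the notation of §1.1. Put $G_v=\mathbf G(k_v)$, $G_S=\prod'_{v\in S}G_v$ and $K=\prod_{v\in S}\mathbf G(\mathcal O_v)$. We use the following facts [PR, Chapters 5–7].

- The group $G$ is connected, $\Lambda$ is a lattice in $G\times G_S$, and $\Lambda\cap K=\Gamma$.
- By strong approximation, $\Lambda$ is dense in $G_S$. It is also dense in $G\times G_{S\setminus\{v\}}$ whenever $v\in S$ and $r_v\ge1$.
- If $r_v\ge1$, then $G_v$ is perfect and generated by unipotent elements, and it has no proper subgroup of finite index. The remaining $G_v$ are compact and finite in number.

Let $\pi$ have finite $\Gamma$-dimension, with cutoff $T_0\in B(H)$. Write $\lambda(x)=\pi(\lambda)x\pi(\lambda)^*$, and put

$$\mathcal M=\operatorname{Ind}_\Lambda^{G\times G_S}B(H),\qquad\mathcal K_\pi=L^2(\mathcal M).$$

Each coset $dK$ meets $\Lambda$ in exactly one coset of $\Gamma$. So (2) holds with $B=K$, and $G$ has a cutoff in $\mathcal M$.

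Let $\mathcal P_0$ be the union of the commutants $\pi(\Lambda\cap K')'$, over all compact open subgroups $K'\subset G_S$. For $x\in\mathcal P_0$, the map $\lambda\mapsto\lambda(x)$ extends to a locally constant function on $G_S$. This embeds $\mathcal P_0$ in $\mathcal M^G$, and the action of $\Lambda$ on $\mathcal P_0$ becomes right translation on $G_S$. By §2.1, we obtain a faithful $\Lambda$-invariant finite trace $\tau$ on $\mathcal P_0$, normal on each $\pi(\Lambda\cap K')'$.

The next proposition does not use (1).

**Proposition 5.1.** *Suppose that $v\in S$, that $r_v\ge1$, and that $G_v$ has a nonzero invariant vector in $\mathcal K_\pi$. Then $\pi$ has a nonzero subrepresentation $\sigma|_\Lambda\otimes\rho$, with $\sigma$ a continuous projective representation of $G$ and $\dim\rho<\infty$.*

*Proof.* **Step 1: continuous compact operators.** Put $J=G\times G_{S\setminus\{v\}}$. An invariant vector is a locally square-integrable $\Lambda$-equivariant map $a:J\to HS(H)$. After right convolution by a suitable element of $C_c(J)$, we may assume that $a$ is continuous and nonzero.

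Let $\mathcal A$ consist of the compact operators $b$ such that $\|\lambda_n(b)-b\|\to0$ whenever $\lambda_n\to1$ in $J$. This is a $\Lambda$-invariant C\*-algebra. It is nonzero, because it contains the values of $a$. Since $\Lambda$ is dense in $J$, its action on $\mathcal A$ extends to a point-norm continuous action of $J$.

Like any C\*-algebra of compact operators, $\mathcal A$ is a direct sum of blocks. Each block has the form $\mathbb K(H_1)\otimes1$ on a subspace $zH=H_1\otimes\mathbb C^d$ with $d<\infty$, where $\mathbb K$ denotes the compact operators.

**Step 2: every block has a finite orbit.** Fix a block. Its stabilizer $J_1\subset J$ is open, since a minimal projection moved by less than $1$ stays in its block. Thus $J_1$ contains $G$ and a compact open subgroup of $G_{S\setminus\{v\}}$. Hence $z\in\mathcal P_0$.

The projections $\lambda(z)$ are pairwise equal or orthogonal, and all have the same positive trace $\tau(z)$. So there are only finitely many of them. By density of $\Lambda$, the group $J_1$ has finite index in $J$.

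**Step 3: the other noncompact factors act trivially.** Let $u\in S\setminus\{v\}$ with $r_u\ge1$. By Step 2, $J_1=G_u\times J_2$, where $J_2$ is open in the product of the remaining factors and contains $G$.

The action of $J_1$ on $\mathbb K(H_1)$ is given by a continuous projective representation $U$. The operators in $U(G_u)$ and $U(J_2)$ commute up to scalars. These scalars define characters of the perfect group $G_u$, so they equal $1$. Therefore $J_2$ acts trivially on $R=U(G_u)''\otimes1$.

Let $R_0$ consist of the elements of $R$ fixed by an open subgroup of $G_u$. It is ultraweakly dense in $R$ and contained in $\mathcal P_0$. Each $x\in R_0$ has an open stabilizer in $J_1$, so each $G_u$-translate of $x$ is also a $\Lambda$-translate. Hence $\tau|_{R_0}$ is $G_u$-invariant.

Fix a compact open subgroup $K'\subset G_u$, with its Haar probability measure, and put

$$\omega(x)=\tau\Big(\int_{K'}k(x)\,dk\Big)\qquad(x\in R).$$

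This is a faithful normal positive functional. It agrees with $\tau$ on $R_0$, so it is $G_u$-invariant. Thus $g\mapsto|\omega(U(g)\otimes1)|$ is a continuous conjugation-invariant function on $G_u$.

A unipotent element $g$ has conjugates tending to $1$. Hence $|\omega(U(g)\otimes1)|=\omega(z)$, and faithfulness forces $U(g)$ to be scalar. Since unipotent elements generate $G_u$, this group acts trivially on the block. The block was arbitrary, so $G_u$ acts trivially on $\mathcal A$.

**Step 4: conclusion.** By Step 3 and continuity, $G_{S\setminus\{v\}}$ acts on $\mathcal A$ through a compact group. Averaging a nonzero positive element shows that its fixed algebra $\mathcal A_0$ is nonzero. On $\mathcal A_0$, the group $\Lambda$ acts through a continuous action of $G$.

Take a block $\mathbb K(H_0)\otimes1$ of $\mathcal A_0$, acting on $H_0\otimes\mathbb C^{d}$ with $d<\infty$. The connected group $G$ preserves this block and acts on it by a continuous projective representation $\sigma$. So $H_0\otimes\mathbb C^d$ is $\Lambda$-invariant. On this space, $(\sigma(\lambda)\otimes1)^*\pi(\lambda)$ commutes with $\mathbb K(H_0)\otimes1$. It therefore has the form $1\otimes\rho(\lambda)$. ∎

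**Proof of Theorem A.** By (1), there is a finite product $D$ of groups $G_v$, with $v\in S$ and $r_v\ge2$, whose rank exceeds that of $G$. By Theorem D, one of these $G_v$ has almost invariant vectors in $\mathcal K_\pi$. By property (T), it has a nonzero invariant vector.

Proposition 5.1 now gives a nonzero subrepresentation $\sigma|_\Lambda\otimes\rho$. Finite $\Gamma$-dimension passes to subrepresentations, by compressing the cutoff. So a maximal orthogonal family of such subrepresentations spans $H$.

Consider one summand $H_0\otimes\mathbb C^d$, with cutoff $T_0$, and put $T_1=d^{-1}(\mathrm{id}\otimes\operatorname{Tr})(T_0)$. Then $\sum_\gamma\sigma(\gamma)T_1\sigma(\gamma)^*=1$, so

$$\int_G\sigma(g)T_1\sigma(g)^*\,dg=\operatorname{vol}(G/\Gamma)\,1 .$$

Choose a Borel lift of $\sigma$. The map $\eta\mapsto(g\mapsto T_1^{1/2}\sigma(g)^*\eta)$ is then a multiple of an isometric embedding of $\sigma$ into the twisted regular representation on $L^2(G;H_0)$.

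If $\pi$ is irreducible, then so is $\sigma$, which therefore belongs to the projective discrete series. The orthogonality relations give $\operatorname{Tr}T_1=d_\sigma\operatorname{vol}(G/\Gamma)$. This is the dimension formula. ∎

**Proof of the Corollary.** For $n\ge3$, the universal cover of $\mathrm{SL}_n(\mathbb R)$ has no discrete series, by Harish-Chandra's criterion. This gives the second assertion.

For the first, we show that a finite-dimensional projective representation $\rho$ of $\mathrm{Sp}_{2n}(\mathbb Q)$, $n\ge1$, is scalar. The characters of a root subgroup $\mathbb Q$ occurring in $\rho\otimes\bar\rho$ form a finite set. This set is invariant under multiplication by nonzero rational squares. So each such character satisfies $\chi((t^2-1)x)=1$ for all $x$ and some $t^2\ne1$, and is therefore trivial. Root subgroups generate the group, so $\rho$ is scalar. Now apply Theorem A.

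Conversely, a projective discrete series representation has finite dimension over a lattice, and it stays irreducible on a dense subgroup. ∎

## 6. Proof of Theorem C

### 6.1. An extension satisfying the Ramanujan bound

The group $\Lambda_p$ acts on the $(p+1)$-regular Bruhat–Tits tree, transitively on oriented edges. The group $\Gamma=\mathrm{PSL}_2(\mathbb Z)$ is the stabilizer of a vertex $v_0$.

**Lemma 6.1.** *Let $p$ be odd. There is a free subgroup $\Sigma\subset\Lambda_p$ of rank $(p+1)/2$ with the following properties.*

- *$\Sigma$ acts simply transitively on the vertices.*
- *Its symmetric free generating set $\mathcal S$ carries $v_0$ to its $p+1$ neighbours.*
- *Every point of $\Lambda_p/\Sigma$ other than $\Sigma$ has trivial or cyclic stabilizer in $\Sigma$.*

*Proof.* Label the neighbours of $v_0$ as $v_s$, where $s$ runs over $(p+1)/2$ letters and their inverses. Choose points $x_s\in\mathbb P^1(\mathbb R)$ in distinct $\Gamma$-orbits. Sufficiently small disjoint closed intervals $I_s$ around them have the following property.

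$(*)$ If $\gamma\in\Gamma$ maps three points from three distinct intervals into three distinct intervals, then $\gamma=1$.

Indeed, $\Gamma$ acts properly on triples of distinct points. If $(*)$ failed for arbitrarily small intervals, some $\gamma\ne1$ would map three of the $x_s$ into $\{x_s\}$. It would then fix all three, which is impossible.

For each letter $s$, choose an element of $\Lambda_p$, also called $s$, that carries the oriented edge $(v_{s^{-1}},v_0)$ to $(v_0,v_s)$. We may multiply it on the left by any element of the principal congruence subgroup $\Gamma(p)$, since that group fixes all neighbours of $v_0$. As a lattice, $\Gamma(p)$ can move any proper closed subset of the circle into any nonempty open set. So we can arrange that

$$s\big(\mathbb P^1(\mathbb R)\setminus\operatorname{int}I_{s^{-1}}\big)\subset\operatorname{int}I_s .$$

The same inclusion then holds with $s$ and $s^{-1}$ exchanged.

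The orbit map from the Cayley tree of the free group on these letters to the Bruhat–Tits tree is locally bijective. It is therefore an isomorphism. Thus the generated group $\Sigma$ is free and simply transitive, and $\Lambda_p=\Gamma\Sigma$ with $\Gamma\cap\Sigma=\{1\}$. By ping-pong, each nontrivial element of $\Sigma$ is hyperbolic, and its attracting fixed point lies in the interval of its first letter.

Suppose that some $\Sigma$-orbit in $\Lambda_p/\Sigma$ has noncyclic stabilizers. The core graph of a rank-two subgroup of a free group has a vertex of degree at least three. Hence some point $\gamma\Sigma$ of the orbit, with $\gamma\in\Gamma$, is fixed by nontrivial elements $u_1,u_2,u_3\in\Sigma$ with distinct first letters.

The elements $u_i'=\gamma^{-1}u_i\gamma$ lie in $\Sigma$. They also have distinct first letters, because $\gamma$ fixes $v_0$ and maps $u_i'v_0$ to $u_iv_0$. Now $\gamma$ maps the attracting points of the $u_i'$ to those of the $u_i$. By $(*)$, $\gamma=1$, so the orbit is $\{\Sigma\}$. ∎

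Regard representations with either of our two multipliers as ordinary representations of the preimage of $\Lambda_p$ in $\mathrm{SL}_2(\mathbb R)$, with $-1$ acting by a fixed sign $\epsilon$. Lift the free group $\Sigma$. Let $\pi_1$ be induced from the character of $\Sigma\times\{\pm1\}$ that is trivial on $\Sigma$ and equals $\epsilon$ at $-1$.

Since $\Gamma$ acts simply transitively on $\Lambda_p/\Sigma$, the representation $\pi_1$ extends the twisted regular representation of $\Gamma$. The basis vector $\delta$ at the coset $\Sigma$ is a $\Sigma$-invariant cyclic trace vector.

The map $x\mapsto x\delta$ identifies $L^2(M)$ with the space of $\pi_1$. The set $\mathcal S$ represents $\Gamma w\Gamma/\Gamma$, so

$$\Psi_{\pi_1}(x)\delta=\sum_{s\in\mathcal S}\pi_1(s)\,x\delta .$$

By Lemma 6.1, the representation of $\Sigma$ on $\delta^\perp$ is a sum of representations induced from characters of amenable subgroups. It is therefore weakly contained in the regular representation. Kesten's formula for the norm of the adjacency operator of the $(p+1)$-regular tree gives

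$$\nu(\pi_1)\le2\sqrt p .$$

### 6.2. Proof of part 1

The discrete series $\sigma_k$ of weight $k$ has $\Gamma$-dimension $(k-1)/12$ [GHJ, §3.3]. Put $\pi_0=\sigma_2\oplus\sigma_{12}$ if $\epsilon=1$, and $\pi_0=\sigma_7\oplus\sigma_7$ if $\epsilon=-1$. Then $\pi_0$ has $\Gamma$-dimension one, so we may assume that $\pi_0=\pi_1$ on $\Gamma$.

Every reducible extension $\pi$ has $\nu(\pi)=p+1$, because elements of its commutant are eigenvectors of $\Psi_\pi$ with this eigenvalue. In particular $\nu(\pi_0)=p+1$.

We join $\pi_0$ to $\pi_1$ by bending. The action on the tree gives

$$\Lambda_p=\Gamma*_{\Gamma_0}\Gamma_0^+,\qquad \Gamma_0=\Gamma_0(p),\quad \Gamma_0^+=\langle\Gamma_0,w\rangle .$$

The restrictions of $\pi_0$ and $\pi_1$ to $\Gamma_0^+$ are normal modules over its twisted group factor, both of dimension $(p+1)/2$. So they are conjugate by a unitary. This unitary lies in $M_0=\pi_0(\Gamma_0)'$, and we write it as $e^{ib}$ with $b=b^*\in M_0$.

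For $0\le t\le1$, define $\pi_t$ to be $\pi_0$ on $\Gamma$ and $e^{itb}\pi_0e^{-itb}$ on $\Gamma_0^+$. Then $\pi_t(w)=y_t\pi_0(w)$ for a norm-continuous path of unitaries $y_t\in M_0$. Let $E_M:M_0\to M$ be the trace-preserving expectation. We have

$$\Psi_{\pi_t}(x)=(p+1)\,E_M\big(y_t\,\pi_0(w)x\pi_0(w)^*\,y_t^*\big).$$

Hence $\Psi_{\pi_t}$ is a norm-continuous path of operators on $L^2(M)$. The continuous function $t\mapsto\nu(\pi_t)$ takes every value in $[2\sqrt p,p+1]$. Whenever its value is less than $p+1$, the representation $\pi_t$ is irreducible.

Finally we compare with the formulation in [R]. There the Ramanujan property is stated as temperedness of the representation on $L^2(\mathcal P)\ominus\mathbb C1$ of the closure of $\Lambda_p$ in $\mathrm{PGL}_2(\mathbb Q_p)$. The $\Gamma$-fixed subspace of this representation is $L^2(M)\ominus\mathbb C1$.

The closure contains $\mathrm{PSL}_2(\mathbb Q_p)$ with index two. The only nontempered irreducible unitary representations of $\mathrm{SL}_2(\mathbb Q_p)$ are the trivial one and the spherical complementary series. So the Ramanujan property is equivalent to $\nu(\pi)\le2\sqrt p$.

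The actions on $\mathcal P$ defined by the $\pi_t$ differ by the cocycles $g\mapsto\pi_t(g)\pi_0(g)^*$. Some have the Ramanujan property and others do not. This disproves the conjecture. ∎

### 6.3. Proof of parts 2 and 3

Suppose that $\pi$ has a gap at $p$ and at $q$. Apply Theorem D to the algebra $\mathcal M$ of Section 5, with $G=\mathrm{SL}_2(\mathbb R)$ and $D=\mathrm{SL}_2(\mathbb Q_p)\times\mathrm{SL}_2(\mathbb Q_q)$. One of the two factors has almost invariant vectors in $\mathcal K_\pi$. By the gap hypothesis, it has a nonzero invariant vector. Proposition 5.1 and the rest of the proof of Theorem A now apply. This proves part 2.

Let $\Lambda=\mathrm{SL}_2(\mathbb Q)$, and suppose that $\pi$ is irreducible, of finite dimension over $\mathrm{SL}_2(\mathbb Z)$, and Ramanujan at every prime. By part 2 and the proof of the Corollary, $\pi$ is the restriction of a projective discrete series representation $\sigma$.

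For any such restriction, the map $a(g,d)\mapsto\sigma(g)^*a(g,d)\sigma(g)$ gives an isomorphism of $\mathrm{SL}_2(\mathbb A_f)$-representations

$$\mathcal K_\pi\cong L^2\big(\mathrm{SL}_2(\mathbb Q)\backslash\mathrm{SL}_2(\mathbb A)\big)\otimes HS(H),$$

with trivial action on the second factor. By strong approximation, the $\mathrm{SL}_2(\mathbb Q_p)$-invariant vectors in the first factor are the constants. Thus $\pi$ is Ramanujan at $p$ exactly when $\mathrm{SL}_2(\mathbb Q_p)$ acts by a tempered representation on the complement of the constants. This is the Ramanujan–Petersson conjecture at $p$, and both directions of part 3 follow. ∎

## References

[AD] C. Anantharaman-Delaroche, Amenability and exactness for dynamical systems and their C\*-algebras, *Trans. Amer. Math. Soc.* 354 (2002).

[AS] M. Atiyah, W. Schmid, A geometric construction of the discrete series for semisimple Lie groups, *Invent. Math.* 42 (1977).

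[Be] B. Bekka, Operator-algebraic superrigidity for $\mathrm{SL}_n(\mathbb Z)$, $n\ge3$, *Invent. Math.* 169 (2007).

[BIP] R. Boutonnet, A. Ioana, J. Peterson, Properly proximal groups and their von Neumann algebras, *Ann. Sci. Éc. Norm. Supér.* 54 (2021).

[BJ] A. Borel, L. Ji, *Compactifications of Symmetric and Locally Symmetric Spaces*, Birkhäuser, 2006.

[CH] M. Cowling, U. Haagerup, Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one, *Invent. Math.* 96 (1989).

[Con] A. Connes, Classification of injective factors, *Ann. of Math.* 104 (1976).

[Cow] M. Cowling, Sur les coefficients des représentations unitaires des groupes de Lie simples, in *Lecture Notes in Math.* 739, Springer, 1979.

[CP] D. Creutz, J. Peterson, Character rigidity for lattices and commensurators, arXiv:1311.4513.

[DHI] D. Drimbe, D. Hoff, A. Ioana, Prime II$_1$ factors arising from irreducible lattices in products of rank one simple Lie groups, *J. Reine Angew. Math.* 757 (2019).

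[DKP] C. Ding, S. Kunnawalkam Elayavalli, J. Peterson, Properly proximal von Neumann algebras, *Duke Math. J.* 172 (2023).

[Ge] L. Ge, Applications of free entropy to finite von Neumann algebras, II, *Ann. of Math.* 147 (1998).

[GHJ] F. Goodman, P. de la Harpe, V. Jones, *Coxeter Graphs and Towers of Algebras*, Springer, 1989.

[HM] R. Howe, C. Moore, Asymptotic properties of unitary representations, *J. Funct. Anal.* 32 (1979).

[IM] Y. Isono, A. Marrakchi, Tensor product decompositions and rigidity of full factors, *Ann. Sci. Éc. Norm. Supér.* 55 (2022).

[IPR] I. Ishan, J. Peterson, L. Ruth, Von Neumann equivalence and properly proximal groups, *Adv. Math.* 438 (2024).

[MP] J. Mingo, W. Phillips, Equivariant triviality theorems for Hilbert C\*-modules, *Proc. Amer. Math. Soc.* 91 (1984).

[Oh] H. Oh, Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants, *Duke Math. J.* 113 (2002).

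[OP] N. Ozawa, S. Popa, Some prime factorization results for type II$_1$ factors, *Invent. Math.* 156 (2004).

[Oz] N. Ozawa, Solid von Neumann algebras, *Acta Math.* 192 (2004).

[PR] V. Platonov, A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.

[R] F. Rădulescu, The operator algebra content of the Ramanujan–Petersson problem, arXiv preprint (2013); *J. Noncommut. Geom.*, doi:10.4171/JNCG/353.

[SF] *Spectral Frontiers*, arXiv:2612.00194, reporting OpenAI's *Arithmetic rigidity of lattice von Neumann algebras* (October 2026).

[Y] J. Yang, The Atiyah–Schmid formula for reductive groups, arXiv:2503.13929.

[Z] R. Zimmer, *Ergodic Theory and Semisimple Groups*, Birkhäuser, 1984.
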